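\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathbb X}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathcal U}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\RR}{\mathbf R}
\newcommand{\sHom}{\mathcal Hom}
\newcommand{\sEnd}{\mathcal End}
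\newcommand{\Lotimes}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\thick}{\mathsf{thick}}
\DeclareMathOperator{\vect}{\mathsf{vect}}
\DeclareMathOperator{\coh}{\mathsf{coh}}

\begin{document}

\title[Descent of NCCRs and Fano orbifold surfaces]{Descent of non-commutative crepant resolutions and $2$-cluster tilting on Fano orbifold surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14A22, 14F08, 14J45, 16G50}
\keywords{Non-commutative crepant resolution, cluster tilting subcategory, log del Pezzo surface, Geigle-Lenzing projective plane, Looijenga pair}

\begin{abstract}
Let $\X$ be a Fano orbifold surface over $\C$ that has an anticanonical curve with at worst nodes. We show that $\vect\X$ has a $2$-cluster tilting subcategory with finitely many indecomposables up to twist if and only if the weighted curves of $\X$ are rational. The anticanonical ring of $\X$ then has a non-commutative crepant resolution. The main tool is a theorem on arbitrary Gorenstein threefolds: a non-commutative crepant resolution induces one on every projective crepant partial resolution. As an application, finiteness for Geigle-Lenzing projective planes is preserved when the weights are lowered.
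\end{abstract}

\maketitle

\section{Introduction}

A weighted projective line in the sense of Geigle and Lenzing \cite{GL} has finitely many indecomposable vector bundles up to twist exactly when it is Fano. Herschend, Iyama, Minamoto and Oppermann \cite{HIMO} asked what becomes of this fact in higher dimension. On a Geigle-Lenzing (GL) projective plane $\X$ one replaces $\vect\X$ by a $2$-cluster tilting subcategory, and calls $\X$ \emph{$2$-VB finite} if some such subcategory has finitely many indecomposables up to twist. These subcategories are where $2$-tilting bundles, and hence $2$-representation infinite algebras \cite{HIO}, are found. For type $(2,2,2,p)$, Chen, Ruan and Weng \cite{CRW} classify the tilting bundles in a family of them.

The same question can be asked for any Fano orbifold surface. It amounts to asking for a graded non-commutative crepant resolution (NCCR) of the anticanonical ring, which is a Gorenstein threefold singularity. Van den Bergh \cite{V1} constructed one for smooth del Pezzo surfaces, and these NCCRs are now classified \cite{NV,Bou}. Tomonaga \cite{To1} treated Du Val del Pezzo surfaces while proving a conjecture of Chan \cite{Ch} for varieties. The toric case is due to Broomhead \cite{Bro}, with other proofs in \cite{IU,SpV}. Several families of GL planes are treated in \cite{HIMO}; see also \cite{HN} for constructions with bundles of higher rank. These results depend on the surface being Gorenstein, toric, or given by an explicit equation.

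In this paper we prove an existence theorem that needs none of these assumptions. \emph{A Fano orbifold surface with an anticanonical curve having at worst nodes is $2$-VB finite if and only if its weighted curves are rational} (Theorem \ref{thm:main}). In particular, the anticanonical ring of every log del Pezzo surface with a log canonical anticanonical curve has an NCCR. There is no restriction on the weights, the Gorenstein index or the Picard number. The theorem contains the existence of NCCRs for toric and for Du Val del Pezzo surfaces as special cases.

The proof rests on a general property of threefolds. \emph{If a Gorenstein threefold $\Spec R$ has an NCCR, then so does every affine open subset of every projective crepant partial resolution of $\Spec R$} (Theorem \ref{thm:descent}). The fibres may be surfaces, and the singularities need not be isolated. For toric NCCRs, this is what Ishii and Ueda \cite{IU} achieve by removing a corner from a lattice polygon. Models with fibres of dimension at most one are studied in \cite{V2,To2}.

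Several ideas in the proof come from elsewhere. We extend a module across the non-compact exceptional divisors as a full sheaf, following Artin and Verdier \cite{AV}. Across the compact ones we choose the extension by a slope condition, in the spirit of Langton \cite{La} and of the optimal extensions of Chen and Sun \cite{CS}. The last step of the descent theorem is the Calabi-Yau splitting argument of \cite{BKR}. Blow-ups are handled by adapting Van den Bergh's tilting bundle \cite{V2}.

We construct $2$-cluster tilting subcategories. We do not show that they always contain a $2$-tilting bundle; see Remark \ref{rem:slice}.

The paper has five further sections. Section \ref{sec:prelim} fixes notation and relates $2$-VB finiteness to graded NCCRs. Section \ref{sec:descent} proves the descent theorem. In Section \ref{sec:operations} we show that NCCRs of anticanonical rings survive contractions, lowering of weights and suitable blow-ups. Section \ref{sec:main} deduces the existence theorem, and Section \ref{sec:GL} returns to GL planes.

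\section{Preliminaries}\label{sec:prelim}

This section collects the facts used later. We work over $\C$, and we refer to \cite{KM} for birational geometry. Gradings are $\Z$-gradings, which we identify with $\C^*$-actions.

\subsection{Non-commutative crepant resolutions}
By a \emph{threefold} we mean a normal three-dimensional variety with Gorenstein rational (equivalently, Gorenstein canonical) singularities. Rationality is automatic for a normal Gorenstein variety with an NCCR \cite{StV}.

Let $Z=\Spec R$ be an affine threefold. A nonzero reflexive $R$-module $M$ \emph{gives an NCCR} if $\Lambda=\End_R(M)$ is maximal Cohen-Macaulay (MCM) over $R$ and has finite global dimension. A reflexive sheaf on a threefold gives an NCCR if it does so on every affine open subset. We use the following standard facts \cite{V1,IR,IW}.
\begin{itemize}
\item The functor $\Hom_R(M,-)$ is an equivalence from reflexive $R$-modules to $\Lambda$-modules that are reflexive over $R$.
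\item Suppose that $\Lambda$ is MCM and that all simple $\Lambda$-modules have finite projective dimension. Then $\Lambda$ has global dimension $3$, and for every prime $\pp$, each $\Lambda_\pp$-module that is MCM over $R_\pp$ is projective.
\item For a reflexive sheaf $T$ and $\EE=\sEnd(T)$, the trace form gives an isomorphism of bimodules $\EE\simeq\EE^*:=\sHom(\EE,\OO)$.
\end{itemize}

If $R$ is graded, a \emph{graded NCCR} is a graded module $M$ giving an NCCR. We call it \emph{pointed} if it has a graded direct summand $L$ of rank one. Replacing $M$ by $(M\otimes L^*)^{**}$, we may then assume that $R$ is a direct summand.

\subsection{Crepant models}
A \emph{crepant model} of $Z$ is a projective birational morphism $f\colon Y\to Z$ with $Y$ normal and $K_Y=f^*K_Z$. Then $Y$ is a threefold, $\RR f_*\OO_Y=\OO_Z$ and $f^!\OO_Z\simeq\OO_Y$. Thus Grothendieck duality gives, for $K\in D^b(\coh Y)$,
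\begin{equation}\label{eq:GD}
\RR\!\Hom_Y(K,\OO_Y)\simeq\RR\!\Hom_R(\RR\Gamma(Y,K),R).
\end{equation}
Now localize $R$ at a prime of height $n$, and let $E$ be the closed fibre. Writing $(-)^\vee$ for the Matlis dual, local duality turns \eqref{eq:GD} into
\begin{equation}\label{eq:LD}
H^i(Y,K)^\vee\simeq H^{n-i}_E(Y,\RR\sHom(K,\OO_Y)).
\end{equation}

\begin{lemma}\label{lem:open}
Let $R\subset R'$ be coordinate rings of affine threefolds with the same fraction field. Suppose that one rational $3$-form $\Omega$ generates both canonical modules. Then $\Spec R'$ is an open subset of a crepant model $Y$ of $\Spec R$. If $R\subset R'$ is an inclusion of graded rings, then $Y$ and an ample line bundle on it can be chosen $\C^*$-equivariant.
\end{lemma}

\begin{proof}
Let $Y_1$ be a $\mathbb Q$-factorial terminalization of $Z=\Spec R$ \cite[Corollary 1.4.3]{BCHM}. Its prime divisors are exactly the divisorial valuations with a centre on $Z$ and discrepancy zero. These include all prime divisors of $\Spec R'$. Let $D$ be the sum of the finitely many remaining prime divisors of $Y_1$. Then $R'=\bigcup_mH^0(Y_1,mD)$ by normality.

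For small $\varepsilon>0$ the pair $(Y_1,\varepsilon D)$ is klt, and $K_{Y_1}\sim0$. By \cite[Theorem 1.2]{BCHM} it has a log canonical model over $Z$, namely $Y=\Proj\bigoplus_mH^0(Y_1,mD)$. The map $Y_1\dashrightarrow Y$ extracts no divisor, so $\Omega$ generates $\omega_Y$ and $Y$ is a crepant model. The section $1\in H^0(Y_1,D)$ is invertible exactly on $\Spec R'$.

In the graded case $\C^*$ preserves the set of valuations defining $Y_1$ and the subset defining $D$. Hence each $H^0(Y_1,mD)$ is a graded subspace of $R'$.
\end{proof}

\subsection{Fano orbifold surfaces}
An \emph{orbifold surface} is a projective klt surface pair $(S,\Delta)$ with $\Delta=\sum(1-1/p_i)D_i$ and integers $p_i\ge2$. Locally such a pair is the quotient of a smooth surface by a finite group, with branch divisor $\Delta$. So it is the coarse space of a smooth Deligne-Mumford stack $\X$ with trivial generic stabilizer, and we write $\X=(S,\Delta)$. The $D_i$ are the \emph{weighted curves}. A GL plane is the case where $S=\P^2$ and the $D_i$ are lines in general position.

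Put $A=-(K_S+\Delta)$. We call $\X$ \emph{Fano} if $A$ is ample, and \emph{weak Fano} if $A$ is nef and big. In the latter case $S$ is rational and $A$ is semiample.

Choose a rational $2$-form $\eta$, and take $K=\operatorname{div}\eta$ on every birational model of $S$. For $\X$ weak Fano put
\[
R(\X)=\bigoplus_{\ell\ge0}H^0(S,\lfloor\ell A\rfloor)u^\ell\subset\C(S)[u],\qquad
Y(\X)=\Spec_S\bigoplus_{\ell\ge0}\OO_S(\lfloor\ell A\rfloor)u^\ell .
\]
Then $Y(\X)$ is the coarse space of the total space of $\omega=\omega_\X$. The stabilizers of that total space act through $\mathrm{SL}_3$. Hence $Y(\X)$ is a threefold, and its canonical sheaf is generated by $\Omega=\eta\wedge du$. Since $A$ is semiample and big, $Y(\X)\to\Spec R(\X)$ is projective and birational. By Grauert-Riemenschneider vanishing, $\Spec R(\X)$ is a threefold whose canonical module is generated by $\Omega$. For a GL plane, $R(\X)$ is the Veronese ring $R^{(\vec\omega)}$ of \cite{HIMO}.

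\subsection{$2$-cluster tilting subcategories}
A functorially finite subcategory $\UU$ of $\vect\X$ is \emph{$2$-cluster tilting} if
\[
\UU=\{W\mid\Ext^1(\UU,W)=0\}=\{W\mid\Ext^1(W,\UU)=0\}
\]
and every bundle is both a quotient and a subbundle of objects of $\UU$.

\begin{definition}
A Fano orbifold surface $\X$ is \emph{$2$-VB finite} if there is a bundle $V$ such that $\UU_V:=\add\{V\otimes\omega^\ell\mid\ell\in\Z\}$ is $2$-cluster tilting in $\vect\X$.
\end{definition}

For GL planes this agrees with \cite{HIMO}, where the following relation also appears in that setting.

\begin{proposition}\label{prop:dictionary}
A Fano orbifold surface $\X$ is $2$-VB finite if and only if $R=R(\X)$ has a graded NCCR. In this case every bundle has a two-term resolution by objects of $\UU_V$.
\end{proposition}

\begin{proof}
Let $\mm$ be the irrelevant ideal. The complement of the zero section in the total space of $\omega$ has coarse space $\Spec R\setminus\{\mm\}$, and the two agree in codimension one. Reflexive sheaves on $\X$ are locally free. Therefore
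\[
V\mapsto M_V:=\bigoplus_{\ell\in\Z}H^0(\X,V\otimes\omega^{-\ell})
\]
is an equivalence from $\vect\X$ to graded reflexive $R$-modules. Moreover $\Hom_R(M_V,M_W)=M_{V^*\otimes W}$ and $H^2_\mm(M_V)=\bigoplus_\ell H^1(\X,V\otimes\omega^{-\ell})$. So $\Hom_R(M_V,M_W)$ is MCM if and only if $\Ext^1(\UU_V,W)=0$. By Serre duality this is also equivalent to $\Ext^1(W,\UU_V)=0$.

Suppose that $M_V$ gives an NCCR $\Lambda$. If $\Hom_R(M_V,M_W)$ is MCM, then it is projective over $\Lambda$, so $W\in\UU_V$. This gives the two equalities. For any $W$, homogeneous generators of $\Hom_R(M_V,M_W)$ define a right $\UU_V$-approximation $U\to W$. At a prime of height at most two, $\Hom_R(M_V,M_W)$ is MCM and hence projective, so $M_U\to M_W$ splits there. By homogeneity it splits locally away from $\mm$, and $U\to W$ is surjective. The dual statements follow by using $V^*$.

Conversely, suppose that $\UU_V$ is $2$-cluster tilting. Then $\Lambda=\End_R(M_V)$ is MCM. A right approximation $U_0\to W$ is surjective, and its kernel $U_1$ satisfies $\Ext^1(\UU_V,U_1)=0$. So $U_1\in\UU_V$, and $\Hom_R(M_V,M_W)$ has projective dimension at most one. The second syzygy of a finitely generated graded $\Lambda$-module is of this form. Thus $\Lambda$ has finite graded global dimension, and hence finite global dimension.
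\end{proof}

\section{Descent to crepant models}\label{sec:descent}

Throughout this section $Z=\Spec R$ is an affine threefold, $f\colon Y\to Z$ is a crepant model, and $\OO(1)$ is an ample line bundle on $Y$. Our aim is the following result.

\begin{theorem}\label{thm:descent}
Suppose that $M$ gives an NCCR of $R$. Then there is a reflexive sheaf $T$ on $Y$ with $f_*T=M$ that gives an NCCR of $Y$. Moreover, $\RR\Gamma$ is an equivalence
\[
D^b(\coh\sEnd(T))\simeq D^b(\operatorname{\mathsf{mod}}\End_R(M)).
\]
A direct sum decomposition of $M$ induces one of $T$ with the same ranks. If $f$, $\OO(1)$ and $M$ are $\C^*$-equivariant, then so is $T$.
\end{theorem}

We first construct $T$, and then compute the cohomology of $\sEnd(T)$.

\subsection{Extending reflexive modules}
Let $I\subset R$ be the ideal of the finitely many points whose fibre has dimension two. Let $E$ be the union of these fibres, and let $j$ be the inclusion of $Y\setminus E$. For a reflexive sheaf $T$ put
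\[
\QQ(T):=j_*j^*T/T=\HH^1_E(T).
\]
By reflexivity, $\QQ(T)$ has no nonzero coherent subsheaf of dimension at most one.

For a coherent sheaf $G$ supported on $E$, write
\[
\chi(G(m))=r(G)\tbinom m2+d(G)m+\chi(G).
\]
The numbers $r(G)$ and $d(G)$ are additive and depend only on the restriction of $G$ to the complement of a finite set. We have $r(G)\ge0$. If $r(G)=0$, then $\dim G\le1$ and $d(G)\ge0$.

By the existence of Harder-Narasimhan filtrations \cite[\S1.6]{HL}, the slope $d/r$ is bounded below on the two-dimensional quotients of a fixed sheaf. It is bounded above on the nonzero subsheaves of a fixed pure two-dimensional sheaf. So we can fix $\beta$ such that
\[
\deg G:=d(G)+\beta r(G)
\]
is non-negative on all quotients of $\OO_Y/I\OO_Y$. Let $\TT$ be the class of coherent sheaves supported on $E$ all of whose quotients have non-negative degree.

\begin{lemma}\label{lem:T}
The class $\TT$ has the following properties.
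\begin{itemize}
\item[(a)] It is closed under quotients and extensions, and contains the sheaves on $E$ of dimension at most one. Membership depends only on the restriction to the complement of a finite set.
\item[(b)] Suppose that $G$ is supported on $E$ and that some map $\OO_Y^n\to G$ has cokernel of dimension at most one. Then $G\in\TT$.
\item[(c)] There is an $m$ such that $\Hom(G,\QQ(\OO(-m)))=0$ for all $G\in\TT$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) follows from the properties of $r$ and $d$ listed above.

(b) The image of $\OO_Y^n$ has a finite $I$-adic filtration. Each factor is a quotient of a sum of copies of $\OO_Y/I\OO_Y$. Now apply (a).

(c) Let $Q\subset\QQ(\OO_Y)$ be the subsheaf killed by $I$. For $0\ne a\in I$ it lies in $a^{-1}\OO_Y/\OO_Y$, so it is coherent. It is zero or pure of dimension two. Since $d(G(-m))=d(G)-m\,r(G)$, all nonzero subsheaves of $Q(-m)$ have negative degree for $m\gg0$. Hence $\Hom(\TT,Q(-m))=0$. Given a nonzero map $G\to\QQ(\OO_Y)(-m)$, take the largest $k$ such that $I^k$ does not kill it. Multiplying by a suitable element of $I^k$ gives a nonzero map $G\to Q(-m)$. So $G\notin\TT$.
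\end{proof}

Let $M$ be a reflexive $R$-module and put $T_0=(f^*M)^{**}$. The map $f^*M\to T_0$ is surjective in codimension one.

\begin{proposition}\label{prop:extension}
Among the coherent sheaves $T'$ with $T_0\subset T'\subset j_*j^*T_0$ and $T'/T_0\in\TT$ there is a largest one, $T$. It is reflexive, $f_*T=M$, and for every finite set $\Sigma$ of closed points of $E$ we have
\begin{equation}\label{eq:key}
\Hom_{Y\setminus\Sigma}(T,\QQ(T))=0.
\end{equation}
\end{proposition}

\begin{proof}
Take $m$ as in Lemma \ref{lem:T}(c). Since $f$ is birational and $Z$ is affine, there is an injection $T_0\to\OO(-m)^n$. It extends to an injection $j_*j^*T_0\to j_*j^*\OO(-m)^n$. For $T'$ as in the statement, the induced map $T'/T_0\to\QQ(\OO(-m))^n$ is zero. So every $T'$ lies in the coherent sheaf $\OO(-m)^n$. The family of these $T'$ is closed under sums, and thus has a largest member $T$.

The sheaf $T^{**}/T$ is supported on $E$ in dimension at most one, so $T=T^{**}$ by maximality. Also by maximality, $\QQ(T)$ has no nonzero subsheaf in $\TT$. The module $f_*T$ contains $M$, is torsion-free, and agrees with $M$ in codimension one. Hence $f_*T=M$.

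Next, every quotient $G$ of $T$ that is supported on $E$ lies in $\TT$. Indeed, the image of $T_0$ in $G$ lies in $\TT$ by Lemma \ref{lem:T}(b), and the quotient of $G$ by this image is a quotient of $T/T_0$.

Finally, consider the image of a map $T\to\QQ(T)$ defined on $Y\setminus\Sigma$. It extends to a quotient of $T$, which lies in $\TT$. It also extends to a coherent subsheaf of $\QQ(T)$. By Lemma \ref{lem:T}(a) this subsheaf lies in $\TT$, so it is zero.
\end{proof}

The construction commutes with direct sums, because $\TT$ is closed under quotients. In the equivariant case $\C^*$ preserves $\TT$, so the largest subsheaf $T$ is equivariant.

\subsection{Cohomology of the endomorphism sheaf}

\begin{proposition}\label{prop:CM}
Suppose that $\Lambda=\End_R(M)$ is MCM. Then $\EE=\sEnd(T)$ is an MCM sheaf on $Y$, and $\RR\Gamma(Y,\EE)=\Lambda$.
\end{proposition}

\begin{proof}
We localize $R$ at a prime $\pp$ and argue by the height of $\pp$. In this proof $E$ denotes the closed fibre and $U=Y\setminus E$. In height at most one, $f$ is an isomorphism and there is nothing to prove. In general, applying $\sHom(T,-)$ to $0\to T\to j_*j^*T\to\HH^1_E(T)\to0$ gives
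\begin{equation}\label{eq:incl}
\HH^1_E(\EE)\subset\sHom(T,\HH^1_E(T)).
\end{equation}
For a torsion-free sheaf, $H^1_E$ is the space of global sections of $\HH^1_E$.

\emph{Case $1$}: $\pp$ has height two. Here $Y$ is a normal surface, so $\EE$ is MCM. We have $T=T_0$, and the cokernel of $f^*M\to T$ has finite length. Since $H^1(Y,\OO_Y)=0$ and $H^2$ vanishes on $Y$, we get $H^1(Y,T)=0$. The map $H^0(Y,T)\to H^0(U,T)=M$ is bijective. Hence $H^1_E(Y,T)=0$, that is, $\HH^1_E(T)$ has no nonzero global section.

A map $T\to\HH^1_E(T)$ therefore kills the image of $f^*M$. Its image then has finite length and no sections, so it is zero. By \eqref{eq:incl} we obtain $H^1_E(Y,\EE)=0$. It follows that $H^0(Y,\EE)=H^0(U,\EE)=\Lambda$. By \eqref{eq:LD} and $\EE\simeq\EE^*$ we also get $H^1(Y,\EE)=0$.

\emph{Case $2$}: $\pp$ has height three. By Case 1, $\RR f_*\EE=\Lambda$ on the punctured spectrum. Thus
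\[
H^0(U,\EE)=\Lambda,\qquad H^1(U,\EE)=H^2_\pp(\Lambda)=0.
\]
If $\dim E\le1$, then $\HH^1_E(T)=0$ by reflexivity. Otherwise $\HH^1_E(T)$ is a direct summand of $\QQ(T)$. In both cases \eqref{eq:key} and \eqref{eq:incl} give
\begin{equation}\label{eq:H1E}
H^1_{E\setminus\Sigma}(Y\setminus\Sigma,\EE)=0\quad\text{for every finite set $\Sigma$ of closed points of }E.
\end{equation}
Taking $\Sigma=\emptyset$, the local cohomology sequence shows that $H^0(Y,\EE)=\Lambda$, that $H^1(Y,\EE)=0$, and that $H^2_E(Y,\EE)$ embeds in $H^2(Y,\EE)$.

Put $\mathbb D=\RR\sHom(\EE,\OO_Y)$. Since $\EE$ is reflexive, there is a triangle
\[
\EE^*\to\mathbb D\to\mathcal X[-1]\to\EE^*[1]
\]
in which $\mathcal X=\mathcal Ext^1(\EE,\OO_Y)$ has finite support $\Sigma$. As $\HH^0_E(\OO_Y)=0$, formula \eqref{eq:LD} gives
\[
H^2(Y,\EE)^\vee\simeq H^1_E(Y,\mathbb D)\simeq\Hom_Y(\EE,\HH^1_E(\OO_Y)).
\]
The sheaf $\HH^1_E(\OO_Y)$ has no nonzero subsheaf of finite length. So the last group embeds in
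\[
\Hom_{Y\setminus\Sigma}(\EE,\HH^1_E(\OO_Y))\simeq H^1_{E\setminus\Sigma}(Y\setminus\Sigma,\mathbb D).
\]
On $Y\setminus\Sigma$ we have $\mathbb D\simeq\EE^*\simeq\EE$, so this group vanishes by \eqref{eq:H1E}. We conclude that $H^1_E(Y,\mathbb D)=0$ and $H^2(Y,\EE)=0$, and hence $H^2_E(Y,\EE)=0$.

The triangle now gives an exact sequence
\[
0=H^1_E(Y,\mathbb D)\to H^0(Y,\mathcal X)\to H^2_E(Y,\EE^*)=0 .
\]
Thus $\mathcal X=0$, and $\EE$ is MCM.
\end{proof}

We can now finish the argument.

\begin{proof}[Proof of Theorem \ref{thm:descent}]
Take $T$ from Proposition \ref{prop:extension}, and put $\EE=\sEnd(T)$ and $\Lambda=\End_R(M)$. By Proposition \ref{prop:CM}, $\EE$ is MCM and $\RR\Gamma(Y,\EE)=\Lambda$.

Let $G\in D^b(\coh\EE)$, and complete the counit to a triangle
\[
P:=\RR\Gamma(Y,G)\Lotimes_\Lambda\EE\longrightarrow G\longrightarrow K\longrightarrow P[1].
\]
Since $\Lambda$ has finite global dimension, $P\in\thick\EE$. Moreover $\RR\Gamma(Y,K)=0$. We have $\EE\simeq\RR\sHom(\EE,\OO_Y)$ as bimodules, so adjunction and \eqref{eq:GD} give
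\[
\RR\!\Hom_\EE(K,\EE)\simeq\RR\!\Hom_Y(K,\OO_Y)\simeq\RR\!\Hom_R(\RR\Gamma(Y,K),R)=0.
\]
Hence $K$ has no nonzero map to an object of $\thick\EE$. In particular $G\simeq P\oplus K$.

Apply this to a simple $\EE$-module $G$ supported at a closed point. It is indecomposable and $\RR\Gamma(Y,G)\ne0$, so $G\simeq P\in\thick\EE$. Thus all simple modules have finite projective dimension over the stalks of $\EE$, and $T$ gives an NCCR.

For general $G$, it follows that $K$ has no nonzero map to a shift of a simple module. So $K=0$. Therefore $D^b(\coh\EE)=\thick\EE$, which gives the equivalence. The remaining assertions were noted after Proposition \ref{prop:extension}.
\end{proof}

Combining this with Lemma \ref{lem:open}, we obtain the form that we shall use.

\begin{corollary}\label{cor:subring}
Let $R\subset R'$ be as in Lemma \ref{lem:open}. If $R$ has an NCCR, then so does $R'$. For an inclusion of graded rings, the same holds for graded NCCRs and for pointed graded NCCRs. \qed
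\end{corollary}

\begin{example}\label{ex:toric}
Let $R_P$ be the Gorenstein toric ring of the cone over a lattice polygon $P$, graded by any one-parameter subgroup of the torus. Choose a lattice triangle $\triangle\supset P$. Then $R_\triangle\subset R_P$ satisfies the hypotheses of Lemma \ref{lem:open}. Moreover $R_\triangle=\C[x,y,z]^G$ for a finite diagonal subgroup $G\subset\mathrm{SL}_3$.

The module $\C[x,y,z]$ gives an NCCR of $R_\triangle$, and it is a sum of rank one modules isomorphic to monomial ideals. Hence $R_P$ has a graded NCCR that is a sum of rank one modules. This recovers Broomhead's theorem \cite{Bro}.
\end{example}

\section{Contractions and blow-ups}\label{sec:operations}

In this section we study how NCCRs of anticanonical rings behave under birational operations on the surface.

\begin{theorem}\label{thm:operations}
Let $\X=(S,\Delta)$ and $\X_0=(S_0,\Delta_0)$ be weak Fano orbifold surfaces, and let $\pi\colon S\to S_0$ be a birational morphism.
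\begin{itemize}
\item[(a)] Suppose that $\pi_*\Delta\ge\Delta_0$. If $R(\X)$ has a graded NCCR, then so does $R(\X_0)$. The same holds for pointed graded NCCRs.
\item[(b)] Suppose that $\pi$ is the blow-up of a smooth point $b\in S_0$, that $\operatorname{Supp}\Delta_0$ is smooth or empty at $b$, and that $\Delta$ is the strict transform of $\Delta_0$. If $R(\X_0)$ has a pointed graded NCCR, then so does $R(\X)$.
\end{itemize}
\end{theorem}

Part (b) requires a partial converse to Theorem \ref{thm:descent}. Its proof follows the construction in \cite[\S3.2]{V2}.

\begin{proposition}\label{prop:ascent}
Let $f\colon Y\to\Spec R$ be a crepant model. Let $H$ be an effective ample Cartier divisor on $Y$ that contains no complete curve. Let $\MM$ be a reflexive sheaf that gives an NCCR of $Y$, is locally free along $H$, and has $\OO_Y$ as a direct summand. Then $R$ has an NCCR given by a module with $R$ as a direct summand. If the data are $\C^*$-equivariant, this is a pointed graded NCCR.
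\end{proposition}

\begin{proof}
A two-dimensional fibre would meet $H$ in a complete curve. So all fibres have dimension at most one, and $H^2$ vanishes on quasi-coherent sheaves. The locus where $\MM$ is not locally free is closed and disjoint from $H$, so it is affine.

Let $L$ be a positive power of $\OO(H)$ that is generated by global sections $s_0,\dots,s_c$. Choose $n$ so large that the dual of
\[
\NN:=\bigoplus_{i=0}^c\MM\otimes L^{-n-i}
\]
is globally generated. Generators of the $R$-module $H^1(Y,\NN)$, taken homogeneous in the equivariant case, define a locally split extension
\begin{equation}\label{eq:ext}
0\to\NN\to\NN'\to\OO_Y^k\to0
\end{equation}
with $H^1(Y,\NN')=0$. Put $T=\OO_Y\oplus\NN'$ and $\EE=\sEnd(T)$. Locally $\add T=\add\MM$, so $T$ gives an NCCR of $Y$.

We have $H^1(Y,T)=0$. The image of $\NN^*\otimes T\to\sHom(\NN,T)$ is a quotient of a sum of copies of $T$, and the cokernel has affine support. Hence $H^1(Y,\sHom(\NN,T))=0$. By \eqref{eq:ext} we get $H^1(Y,\EE)=0$.

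Thus $\Lambda:=\RR\Gamma(Y,\EE)$ is concentrated in degree zero. By \eqref{eq:GD} we have $\RR\!\Hom_R(\Lambda,R)\simeq\Lambda$, so $\Lambda$ is MCM. It agrees in codimension one with $\End_R(M)$ for $M=(f_*T)^{**}$. Both are reflexive, so they are equal. It remains to bound the global dimension.

We claim that a coherent $\EE$-module $G$ with $\RR\Gamma(Y,G)=0$ is zero. The $\EE$-module $P=\sHom(T,\MM)$ is locally a projective generator. By \eqref{eq:ext}, $P\otimes L^{-n-i}$ lies in $\thick\EE$ for $0\le i\le c$. The Koszul complex of $s_0,\dots,s_c$ then shows that $P\otimes L^i\in\thick\EE$ for all $i\in\Z$. So no twist of the coherent sheaf $\sHom_\EE(P,G)$ by a power of $L$ has a nonzero section. This sheaf is therefore zero, and so is $G$.

Let $N$ be a finitely generated $\Lambda$-module, and put $K_N=N\Lotimes_\Lambda\EE$. Then $\RR\Gamma(Y,K_N)=N$, and we have exact sequences
\[
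0\to H^1(Y,\HH^{i-1}K_N)\to H^i(Y,K_N)\to H^0(Y,\HH^iK_N)\to0.
\]
By the claim, $K_N$ has cohomology only in degrees $-1$ and $0$. By adjunction, $\Ext^i_\Lambda(N,N')=\Hom(K_N,K_{N'}[i])$. The stalks of $\EE$ have global dimension at most $3$, and $Y$ has cohomological dimension at most $1$. So this group vanishes for $i>5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:operations}]
(a) Pushing forward sections gives an inclusion of graded rings $R(\X)\subset R(\X_0)$. Both have fraction field $\C(S)(u)$, and $\Omega$ generates both canonical modules. So Corollary \ref{cor:subring} applies.

(b) Write $R=R(\X)$, $R_0=R(\X_0)$ and $Y_0=Y(\X_0)$. We construct a crepant model of $Z=\Spec R$ which is the union of $\Spec R_0$ and a smooth chart.

\emph{Step $1$: Reduction to $\X_0$ Fano.} Let $p$ be the weight of the weighted curve through $b$, with $p=1$ if there is none. Put $A_0=-(K_{S_0}+\Delta_0)$. Then
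\[
A=\pi^*A_0-\tfrac1p\,\pi^{-1}(b).
\]
Since $A$ is nef, $b$ lies on no curve of $A_0$-degree zero. Contracting all such curves, on $S_0$ and on $S$, changes neither $R_0$ nor $R$. So we may assume that $A_0$ is ample. Then $Y_0\to\Spec R_0$ is an isomorphism away from the zero section.

\emph{Step $2$: A flop.} Choose an affine neighbourhood $S^\circ=\Spec C$ of $b$ with \'etale coordinates $z,y$ that vanish simultaneously only at $b$, such that $\Delta_0=(1-1/p)\{z=0\}$ on $S^\circ$. Take $\eta=dz\wedge dy$, and put
\[
t=zu,\qquad w=z^{p-1}u^p,\qquad s=yw,\qquad e=w^{-1}.
\]
Let $k=\lfloor\ell/p\rfloor$. On $S^\circ$ we have
\[
\OO(\lfloor\ell A_0\rfloor)=z^{\ell-k}C,\qquad\pi_*\OO(\lfloor\ell A\rfloor)=z^{\ell-k}(z,y)^k .
\]
Hence over $S^\circ$ the ring of $Y_0$ is $C[t,w]$, with the relation $zw=t^p$. The ring of
\[
\overline Y:=\Spec_{S_0}\bigoplus_{\ell\ge0}\pi_*\OO(\lfloor\ell A\rfloor)u^\ell
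\]
is $C[t,s]$. Away from $b$ we have $\overline Y=Y_0$.

Since $A$ is semiample, $Y(\X)\to\overline Y$ is proper and surjective. The map $Y(\X)\to Z$ is proper, so $\overline Y\to Z$ is proper. As $\overline Y$ is affine over $S_0$, it is projective over $Z$.

Over $S^\circ$, replace $\overline Y$ by the closure of the graph of $w\colon\overline Y\dashrightarrow\P^1$. This changes nothing away from the fibre over $b$, so it defines a variety $Y^+\to\overline Y$. The two charts of the graph are $\Spec C[t,w]$ and $W:=\Spec C[e,t,s]$. Thus $Y^+=Y_0\cup W$.

Since $z=et^p$ and $y=es$, the chart $W$ is the base change of $\mathbb A^3_{e,t,s}\to\mathbb A^2_{z,y}$ along the \'etale map $S^\circ\to\mathbb A^2$. So $W$ is smooth, and on it $\Omega=\pm\,de\wedge ds\wedge dt$. The complement of $Y_0$ in $Y^+$ is the Cartier divisor
\[
H=\{e=0\}\simeq\mathbb A^2,
\]
which is ample over $\overline Y$. Therefore $Y^+$ is a crepant model of $Z$.

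\emph{Step $3$: A contraction.} The divisor $H$ contains no complete curve, so it is nef over $Z$. By the base point free theorem \cite[Theorem 3.24]{KM} it defines a $\C^*$-equivariant contraction $Y^+\to Y$ over $Z$. The contracted curves are the complete curves disjoint from $H$. They lie in the zero section of $Y_0$, which does not meet $W$.

So $Y$ is a crepant model containing $W$ as an open subset, and $H$ is ample on $Y$. The complement of $H$ is affine with ring $\Gamma(Y_0,\OO)=R_0$. That is, $Y=\Spec R_0\cup W$.

\emph{Step $4$: Extension of the module.} Let $R_0\oplus M_1$ be a graded NCCR of $R_0$. The ring $C'=C[t,w^{\pm1}]$ of $W\setminus H$ is regular and has degree zero part $C$. Its homogeneous prime $\mathfrak n=(y,t)$ has height two, and $C'/\mathfrak n=\C[w^{\pm1}]$.

The reflexive module $M_1\otimes C'$ is free at $\mathfrak n$. Lift a homogeneous basis of its reduction modulo $\mathfrak n$. The lifts form a basis after inverting a homogeneous element outside $\mathfrak n$. Multiplying this element by a power of the unit $w$, we may take it in $C$. So after shrinking $S^\circ$, the module $M_1$ has a homogeneous basis on $W\setminus H$.

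Glue $M_1$ to the free $\OO_W$-module on this basis, and call the result $\MM_1$. The equivariant sheaf $\OO_Y\oplus\MM_1$ gives an NCCR on $\Spec R_0$ and is free on the smooth chart $W$. Now Proposition \ref{prop:ascent} applies.
\end{proof}

\section{Orbifold surfaces with a nodal anticanonical curve}\label{sec:main}

In this section we prove the existence theorem. We say that $\X=(S,\Delta)$ has a \emph{nodal anticanonical curve} if $\omega^{-1}$ has a section whose zero divisor on the stack $\X$ is reduced with at worst nodes. Equivalently, there is a divisor $B\ge\lceil\Delta\rceil$ on $S$ such that $K_S+B\sim0$ and $(S,B)$ is log canonical.

\begin{theorem}\label{thm:main}
Let $\X$ be a weak Fano orbifold surface with a nodal anticanonical curve.
\begin{itemize}
\item[(a)] If the weighted curves of $\X$ are rational, then $R(\X)$ has a pointed graded NCCR.
\item[(b)] If $\X$ is Fano, then $\X$ is $2$-VB finite if and only if its weighted curves are rational.
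\end{itemize}
\end{theorem}

We need the following result of Gross, Hacking and Keel. A \emph{Looijenga pair} is a smooth projective rational surface together with a singular nodal anticanonical curve. Such a curve is a cycle of rational curves.

\begin{proposition}[{\cite[Proposition 1.3]{GHK}}]\label{prop:GHK}
After finitely many blow-ups of nodes of the boundary, every Looijenga pair $(S',B')$ admits a birational morphism to a smooth toric surface that maps $B'$ isomorphically onto the toric boundary.
\end{proposition}

Here the boundary of a blow-up at a node is the reduced total transform. The morphism to the toric surface is a composition of blow-ups at smooth points of the successive boundaries, and $B'$ is the strict transform.

\begin{lemma}\label{lem:toric}
Let $\X=(S,\Delta)$ be weak Fano, with $S$ toric and $\Delta$ torus invariant. Then $R(\X)$ has a pointed graded NCCR.
\end{lemma}

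\begin{proof}
Let $v_i$ be the primitive generators of the fan and $p_i\ge1$ the corresponding weights. Take $\eta$ torus invariant. Then $R(\X)$ is spanned by the monomials $\chi^mu^\ell$ with $\langle m,p_iv_i\rangle+\ell\ge0$ for all $i$. This is the ring $R_P$ of Example \ref{ex:toric}, for $P$ the convex hull of the $p_iv_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\rho\colon\widetilde S\to S$ be the minimal resolution, and write
\[
K_{\widetilde S}+\widetilde B=\rho^*(K_S+B),\qquad K_{\widetilde S}+\widetilde\Delta=\rho^*(K_S+\Delta).
\]
By minimality $\widetilde B$ and $\widetilde\Delta$ are effective. The divisor $\widetilde B$ is integral, anticanonical and log canonical, so it is reduced with at worst nodes. It is connected because $\widetilde S$ is rational. Hence it is either a cycle of rational curves or a smooth elliptic curve.

\emph{Case $1$}: $\widetilde B$ is a cycle. Then all weighted curves are rational. By Proposition \ref{prop:dictionary} it suffices to prove (a).

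The divisor $\widetilde B-\widetilde\Delta=\rho^*(B-\Delta)$ is effective, nef and big. Its support is contained in $\widetilde B$ because $\widetilde\Delta\ge0$. It is all of $\widetilde B$ because $(S,\Delta)$ is klt.

Let $(S',B')\to(\widetilde S,\widetilde B)$ be a sequence of blow-ups of nodes as in Proposition \ref{prop:GHK}, and write $B'=\sum B_i$. The pullback of $B-\Delta$ to $S'$ is a nef and big divisor $\sum a_iB_i$ with rational $a_i>0$. Choose a positive integer $N$ such that all $p_i:=N/a_i$ are integers at least $2$, and put
\[
\Delta'=\sum_i\Bigl(1-\frac1{p_i}\Bigr)B_i,\qquad\X'=(S',\Delta').
\]
Then
\[
-(K_{S'}+\Delta')\sim_{\mathbb Q}B'-\Delta'=\frac1N\sum_ia_iB_i .
\]
So $\X'$ is a weak Fano orbifold surface.

Factor the morphism to the toric surface as
\[
S'=S_k\to S_{k-1}\to\dots\to S_0 ,
\]
and let $\Delta_m$ be the image of $\Delta'$ on $S_m$. On surfaces, the pushforward of a nef and big divisor is nef and big. So every $\X_m=(S_m,\Delta_m)$ is weak Fano. By Lemma \ref{lem:toric}, $R(\X_0)$ has a pointed graded NCCR. Each $S_{m+1}\to S_m$ is the blow-up of a smooth point of $\operatorname{Supp}\Delta_m$, and $\Delta_{m+1}$ is the strict transform of $\Delta_m$. Applying Theorem \ref{thm:operations}(b) $k$ times, we see that $R(\X')$ has a pointed graded NCCR.

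Finally, if $B_i$ is not contracted by $S'\to S$, then its coefficient in $\Delta$ is $1-a_i\le1-a_i/N$. Thus the image of $\Delta'$ on $S$ is at least $\Delta$. By Theorem \ref{thm:operations}(a), $R(\X)$ has a pointed graded NCCR.

\emph{Case $2$}: $\widetilde B$ is a smooth elliptic curve. For every $\rho$-exceptional curve $F$ we have
\[
0\le\widetilde B\cdot F=-K_{\widetilde S}\cdot F\le0 .
\]
So $\rho$ is crepant, and $B$ is an elliptic curve in the smooth locus of $S$.

If the weighted curves are rational, then $\Delta=0$. In this case $R(\X)=R(\widetilde S,0)$, and $\widetilde S$ is a weak del Pezzo surface. It is obtained from $\P^2$, $\mathbb F_0$ or $\mathbb F_2$ by blow-ups through weak del Pezzo surfaces. So (a), and with it the `if' part of (b), follows from Lemma \ref{lem:toric} and Theorem \ref{thm:operations}(b).

Otherwise $\Delta=(1-1/p)B$ with $p\ge2$, and the preimage of $B$ in $\X$ is a $\mu_p$-gerbe $i\colon\mathcal B\to\X$. Restrict a bundle to $\mathcal B$ and take the determinant of its weight zero part. This defines a homomorphism $K_0(\X)\to\Pic B$. For $L\in\Pic B$, the derived restriction of $i_*L$ has class $[L]-[L\otimes\mathcal I]$, where the conormal bundle $\mathcal I$ has nonzero weight. So $[i_*L]$ maps to $L$, and $K_0(\X)$ is uncountable.

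On the other hand, $K_0(\X)$ is generated by vector bundles. If $\X$ were Fano and $2$-VB finite, then $K_0(\X)$ would be generated by the countably many objects of $\UU_V$, by Proposition \ref{prop:dictionary}. This proves the `only if' part of (b).
\end{proof}

\begin{example}
(a) Let $\X$ be $\P^2$ with an irreducible nodal cubic $c(x,y,z)=0$ of weight $p\ge2$. It is Fano, and its automorphism group is finite. By Theorem \ref{thm:main}, the ring
\[
R(\X)=\bigl(\C[x,y,z,w]/(w^p-c)\bigr)^{\mu_3}
\]
has an NCCR, where $\mu_3$ acts by scalars on $x,y,z$. If the cubic is smooth instead, then $\X$ is not $2$-VB finite.

(b) The blow-up of $\P(1,1,k)$ in $l\le k+4$ general points is a log del Pezzo surface \cite{CP}. Let $\sigma$ be the negative section of $\mathbb F_k$ and $F$ a fibre. Then $\sigma$, together with a general member of $|\sigma+(k+2)F|$ through the points, gives a nodal anticanonical curve. So all these surfaces are $2$-VB finite. Their Gorenstein indices and Picard numbers are unbounded.

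(c) Let $(S,B)$ be any Looijenga pair whose boundary supports an ample divisor with positive coefficients. The choice of weights in Case 1 makes it a Fano orbifold surface in infinitely many ways, and each of these is $2$-VB finite.
\end{example}

\section{Geigle-Lenzing projective planes}\label{sec:GL}

A GL plane with at least four weighted lines has no anticanonical curve, so Theorem \ref{thm:main} does not apply to it. Theorem \ref{thm:operations} does apply, and gives the following.

\begin{corollary}\label{cor:GL}
\begin{itemize}
\item[(a)] If a Fano GL plane is $2$-VB finite, then so is every GL plane obtained from it by lowering weights or omitting lines.
\item[(b)] Consider a GL plane of type $(p_1,p_2,p_3,p)$ with
\[
\varepsilon:=\frac1{p_1}+\frac1{p_2}+\frac1{p_3}-1>0 .
\]
Blow up $a<1+\varepsilon p$ distinct points of the fourth line that lie on no other weighted line, and keep the weights on the strict transforms. The result is a $2$-VB finite Fano orbifold surface.
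\end{itemize}
\end{corollary}

\begin{proof}
(a) Apply Theorem \ref{thm:operations}(a) with $\pi$ the identity, and use Proposition \ref{prop:dictionary}.

(b) Let $h$ be the pullback of a line and $D$ the strict transform of the fourth line. Then $A\sim_{\mathbb Q}\varepsilon h+D/p$, and $A\cdot D=\varepsilon+(1-a)/p>0$. The divisor $A$ is effective up to $\mathbb Q$-linear equivalence, and it is positive on every other curve. So it is ample. The same holds for the intermediate blow-ups.

Up to order, $(p_1,p_2,p_3)$ is $(2,2,q)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. For these types it is proved in \cite{HIMO} that the plane is $2$-Cohen-Macaulay finite. This means that $\vect\X$ has a $2$-cluster tilting subcategory $\UU_V$ containing all line bundles. So its anticanonical ring has a pointed graded NCCR, and Theorem \ref{thm:operations}(b) applies.
\end{proof}

For the planes of type $(2,2,2,p)$ studied in \cite{CRW}, part (b) allows any $a<1+p/2$.

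\begin{remark}\label{rem:slice}
To obtain a $2$-representation infinite algebra from $\UU_V$ one needs a \emph{slice}, that is, a choice of $V$ with $\Hom(V,V\otimes\omega^\ell)=0$ for all $\ell>0$. The NCCR is then non-negatively graded with Gorenstein parameter one, and its degree zero part $\End(V)$ is $2$-representation infinite by \cite{MM,AIR}.

A slice exists when $V$ is a sum of line bundles: twist each summand so that its $A$-degree lies in $[0,A^2)$. Being a sum of line bundles is preserved by Theorem \ref{thm:operations}(a), because descent preserves the ranks of summands. Part (b) of that theorem can create summands of higher rank. We do not know whether every surface in Theorem \ref{thm:main}(a) has a $2$-tilting bundle.
\end{remark}

\end{document}
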